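# The no-slip Stokes problem in arbitrary convex domains: second derivatives and $L^q$ estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every bounded convex domain in $\mathbb R^n$, $n\ge2$, the Stokes problem with Dirichlet condition and force in $L^2$ has velocity in $H^2$ and pressure in $H^1$. We also prove $W^{1,q}$ estimates, resolvent estimates and maximal regularity for all $1<q<\infty$.

## 1. Results and background

Let $\Omega\subset\mathbb R^n$, $n\ge 2$, be bounded, open and convex, and let it contain a ball of radius $\eta\operatorname{diam}\Omega$. Fix $\vartheta\in(0,\pi)$ and put $\Sigma=\{\lambda\ne0:|\arg\lambda|\le\vartheta\}$. For $\lambda\in\Sigma\cup\{0\}$ consider the weak solution $(u,p)\in H^1_0\times L^2$, with $\int_\Omega p=0$, of
$$\lambda u-\Delta u+\nabla p=f,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.\tag{1}$$

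**Theorem 1.** If $\lambda=0$ and $f\in L^2(\Omega)$, then $u\in H^2(\Omega)$, $p\in H^1(\Omega)$, and
$$\|D^2u\|_{L^2(\Omega)}+\|\nabla p\|_{L^2(\Omega)}\le C_*(n,\eta)\|f\|_{L^2(\Omega)}.$$

**Theorem 2.** Let $1<q<\infty$, $\lambda=0$ and $f=\operatorname{div}G$ with $G\in L^2\cap L^q$. Then
$$\|\nabla u\|_{L^q}+\|p\|_{L^q}\le C(n,\eta,q)\|G\|_{L^q}.$$

**Theorem 3.** Let $1<q<\infty$. Take finitely many $\lambda_j\in\Sigma$ and $f_j\in L^2\cap L^q$, and let $u_j$ be the corresponding solutions of (1). Then
$$\Big\|\Big(\sum_j|\lambda_ju_j|^2\Big)^{1/2}\Big\|_{L^q}\le C(n,\eta,q,\vartheta)\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_{L^q}.$$
Hence the Stokes semigroup is bounded and analytic on $L^q_\sigma(\Omega)$, and the Stokes operator has maximal regularity there.

### Previous results and what is new

*Second derivatives.* For the Laplacian, $H^2$ regularity in convex domains is classical and follows from the Miranda–Talenti inequality [Gr]. For (1) it was known in the following cases:

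- smooth domains [Ga];
- convex polygons (Kellogg–Osborn [KO]);
- three-dimensional convex polyhedra (Dauge [D], Maz'ya–Rossmann [MR]);
- domains whose boundary has small Sobolev multiplier norm (see Breit–Gaudin [BG]).

In general convex domains it was proved for Neumann-type conditions (Tolksdorf [T1]; see also [GS1, MP]). The Dirichlet case is recorded as open in the introduction of [T1]. Theorem 1 settles it in every dimension.

*First derivatives.* In Lipschitz domains the estimate of Theorem 2 holds for
$$|1/q-1/2|<1/(2n)+\varepsilon\tag{2}$$
(Brown–Shen [BS], Geng–Kilty [GK]). Geng and Shen [GS1, Remark 1.4] note that for convex domains even the range $|1/q-1/2|<1/n+\varepsilon$ was unknown. Theorem 2 gives every $q$.

*The resolvent.* Maz'ya [M, Problem 66] raised the question of $L^q$ resolvent estimates for all $1<q<\infty$ in convex domains; see [T1]. For $n=2$ they follow from Geng–Shen [GS2], and for $n=3$ they were recently proved by Shen [S3]. For $n\ge4$ the best range I know of is (2), due to Shen [S2]. Maximal regularity was known in the range (2) for Lipschitz domains [KW, GT], and for all $q$ in $C^1$ domains [L]. Theorem 3 answers the question for $n\ge4$ and gives maximal regularity for all $q$ in every dimension.

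### Method

We start from the scheme of Katzourakis [K]: prove a Miranda–Talenti estimate for a model operator, and transfer it to an operator that is near the model in Campanato's sense by absorbing the difference. Here the scheme works locally. Where the normal oscillates by at most $\delta_0$, the pressure perturbs the *tangential* Miranda–Talenti inequality by only $O(\delta_0)$, however large the curvature is (Section 3).

At the remaining points and scales, solutions decay faster than linearly (Sections 4 and 5). These points are no more numerous than the points of a set of codimension two, so their contributions can be summed (Section 6).

Several other ideas are borrowed. Modifying the radial component of a test field comes from the work of Kozlov, Maz'ya and Schwab [KMS] on three-dimensional cones. Our weight is in the spirit of Mayboroda–Maz'ya [MM]. Counting non-conical scales by a monotone quantity follows Cheeger–Naber [CN]. The passage from boundary decay to $L^q$ bounds follows Shen [S1].

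## 2. Preliminaries

By scaling, $\operatorname{diam}\Omega=1$. By convexity, $\Omega\cap B(x,r)$ contains a ball of radius $\eta r$ whenever $x\in\overline\Omega$ and $r\le1$. Constants depend only on $n,\eta,\vartheta$ unless otherwise indicated. Unlabelled norms, and norms labelled by a set, are $L^2$ norms. Velocities and forces are extended by zero. We use the sector inequality
$$|\lambda\alpha+\beta|\ge c(|\lambda|\alpha+\beta)\qquad(\alpha,\beta\ge0,\ \lambda\in\Sigma\cup\{0\}).\tag{3}$$

Let $U$ be open and convex, of diameter at most $2$, and let it contain a ball of radius $\kappa$. Bogovskii's operator $\mathcal B$ is a linear right inverse of the divergence. For every $1<q<\infty$ it maps mean-zero $L^q(U)$ functions to $W_0^{1,q}(U)$, with norm at most $C(n,q,\kappa)$ [Ga, §III.3]. By duality we have Nečas' inequalities
$$\|\pi-\pi_U\|_U\le C\|\nabla\pi\|_{H^{-1}(U)},\qquad \|\pi\|_U\le C\big(\|\nabla\pi\|_{H^{-1}(U)}+\|\pi\|_{H^{-1}(U)}\big),\tag{4}$$
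where $\pi_U$ is the mean of $\pi$.

Let $D$ be open and convex, and let $B$ be a ball. We call $u$ a *$(\lambda,f)$-solution in $D\cap B$* if

- $u\in H^1(B;\mathbb C^n)$, $u=0$ a.e. outside $D$, and $\operatorname{div}u=0$;
- $\lambda u-\Delta u+\nabla p=f$ in $D\cap B$ for some $p\in L^2(D\cap B)$.

By de Rham's theorem, it suffices to verify the equation against the space $C^\infty_{c,\sigma}(D\cap B)$ of solenoidal test fields.

Fix $s=2n/(n+1)\in(1,2)$. Locally, $W^{1,s}\subset L^2$ and $L^s\subset H^{-1}$. Put
$$N(x,r)^2=r^{-n}\!\int_{B(x,r)}\!|u|^2,\quad E(x,r)^2=r^{-n}\!\int_{B(x,r)}\!|\nabla u|^2,\quad F(x,r)^s=r^{-n}\!\int_{B(x,r)}\!|f|^s .$$
We omit $x$ when it is fixed.

**Lemma 4.** Let $x\in\overline D$, and suppose that $D\cap B(x,r)$ contains a ball of radius $\eta r$. Let $u$ be a $(\lambda,f)$-solution there, with $\lambda\in\Sigma\cup\{0\}$. Then
$$E(r/2)\le C(r^{-1}+|\lambda|^{1/2})N(r)+CrF(r).\tag{5}$$
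If $B(x,r)\subset D$ and $f=0$, then
$$|u(x)|+r|\nabla u(x)|\le CN(r).\tag{6}$$

*Proof.* Take $x=0$, $r=1$ and $1/2\le t<t'\le1$. Normalize $p$ to have mean zero on $D\cap B_{t'}$. By (4),
$$\|p\|_{D\cap B_{t'}}\le C\big(\|\nabla u\|_{B_{t'}}+|\lambda|N(1)+F(1)\big).$$
Test the equation with $\chi^2\bar u$, where $\chi$ is a cutoff between $B_t$ and $B_{t'}$. The Sobolev and Young inequalities give
$$\|\nabla u\|_{B_t}^2\le\tfrac12\|\nabla u\|_{B_{t'}}^2+C(t'-t)^{-2}\big((1+|\lambda|)N(1)^2+F(1)^2\big).$$
The usual iteration in $t$ proves (5).

For (6), each component $w=\partial_iu_j-\partial_ju_i$ of the vorticity satisfies $\lambda w=\Delta w$. By (3), for every cutoff $\chi$,
$$|\lambda|\|\chi w\|^2+\|\chi\nabla w\|^2\le C\|w\nabla\chi\|^2 .$$
Together with (5), this gives
$$(1+|\lambda|^{1/2})\|w\|_{B_{1/3}}\le C\|w\|_{B_{1/2}}\le C(1+|\lambda|^{1/2})N(1).$$
Applying the cutoff inequality to derivatives of $w$, we get $\|w\|_{H^k(B_{1/4})}\le C_kN(1)$ for all $k$. Since $\Delta u$ is the divergence of the vorticity, (6) follows from interior estimates for the Laplacian. ∎

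## 3. A Miranda–Talenti estimate where the boundary is nearly flat

Let $\nu$ denote the outer unit normal.

**Proposition 5.** There is $\delta_0=\delta_0(n,\eta)\in(0,1)$ with the following property. Let $\Omega$ be smooth and convex, and let $(u,p)\in C^\infty(\overline\Omega)$ be a real solution of (1) with $\lambda=0$. Let $B=B(z,r)$ be such that $\Omega\cap B$ contains a ball of radius $\eta r/2$. Suppose that $|\nu(y)-\nu(y')|\le\delta_0$ for all $y,y'$ in the possibly empty set $\partial\Omega\cap B$. Then
$$\int_{\Omega\cap B(z,r/2)}\big(|D^2u|^2+|\nabla p|^2\big)\le C\int_{B}\big(|f|^2+r^{-2}|\nabla u|^2+r^{-4}|u|^2\big).$$

*Proof.* Take $B=B_1$, and rotate so that $|\nu_j|\le\delta_0$ on $\partial\Omega\cap B$ for $j<n$. Normalize $p$ to have mean zero on $U=\Omega\cap B$. Choose $\chi\in C_c^\infty(B)$ equal to $1$ on $B_{1/2}$, and put $w=\chi u$ and $\pi=\chi p$. Then
$$-\Delta w+\nabla\pi=g,\qquad \operatorname{div}w=h:=u\cdot\nabla\chi,\qquad w=0,\ h=0\ \text{ on }\partial\Omega.$$
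By (4),
$$\|g\|+\|\nabla h\|+\|\pi\|\le CY,\qquad Y:=\|f\|_U+\|u\|_{H^1(U)}.$$
With norms taken over $\Omega$, set
$$X=\|D^2w\|+\|\nabla\pi\|,\qquad X_T^2=\sum_{j<n}\|\nabla\partial_jw\|^2.$$
No constant below depends on $\delta_0$.

*Step 1: tangential derivatives control all derivatives.* For $j<n$ we have $\nabla\partial_j\pi=\partial_jg+\Delta\partial_jw$. So (4) gives $\|\partial_j\pi\|\le C(X_T+Y)$. Now use, in this order, the identities
$$\partial_n^2w_n=\partial_nh-\sum_{j<n}\partial_n\partial_jw_j,\qquad \partial_n\pi=g_n+\Delta w_n,\qquad \partial_n^2w=\nabla\pi-g-\sum_{j<n}\partial_j^2w.$$
They yield
$$X\le C(X_T+Y).\tag{7}$$

*Step 2: the model inequality.* Let $\phi$ be smooth on the closure of a smooth bounded convex planar domain $P$, and let it vanish on $\partial P$. The Miranda–Talenti identity [Gr, §3.1] reads
$$2\int_P\det D^2\phi=\int_{\partial P}\kappa|\nabla\phi|^2\ge0,$$
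where $\kappa$ is the curvature. Apply it to the components of $w$ on the sections of $\Omega$ parallel to $e_j,e_k$. Integrating over the sections and summing over $k\ne j$, we get
$$\|\nabla\partial_jw\|^2\le\int_\Omega\Delta w\cdot\partial_j^2w=\int_\Omega(\nabla\pi-g)\cdot\partial_j^2w.\tag{8}$$

*Step 3: the pressure term is a small perturbation.* Fix $j<n$; only the indices $i,k$ are summed. On $\partial\Omega$ we have $\partial_kw_i=\xi_i\nu_k$, where $\xi=\partial_\nu w$ and $\xi\cdot\nu=h=0$. Integrating $\partial_j(\partial_jw_i\,\partial_i\pi)-\partial_i(\partial_jw_i\,\partial_j\pi)$ over $\Omega$ therefore gives
$$\int_\Omega\nabla\pi\cdot\partial_j^2w-\int_\Omega\partial_j\pi\,\partial_jh=\int_{\partial\Omega}\nu_j^2\,\xi\cdot\nabla\pi.\tag{9}$$

For a matrix $M\neq0$ with Frobenius norm $|M|$, define
$$m(M)=\min\{\delta_0,|Me_j|/|M|\},\qquad \Theta(M)=m(M)^2(M-M^{\top}),$$
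and put $\Theta(0)=0$. Since $m\le\delta_0$ and $|\nabla m|\le2/|M|$ a.e., the map $\Theta$ is Lipschitz with constant at most $10\delta_0$. Thus $Z=\Theta(\nabla w)$ is Lipschitz and antisymmetric, and $|\nabla Z|\le10\delta_0|D^2w|$.

At boundary points where $\xi\ne0$ we have $m(\nabla w)=|\nu_j|$. Hence, everywhere on $\partial\Omega$,
$$Z_{ik}\nu_k=\nu_j^2(\xi_i\nu_k-\xi_k\nu_i)\nu_k=\nu_j^2\xi_i.$$
By antisymmetry $Z_{ik}\partial_i\partial_k\pi=0$. So the right side of (9) equals $\int_\Omega\partial_kZ_{ik}\,\partial_i\pi$, and its absolute value is at most $C\delta_0X^2$.

Now (8) and (9) give $X_T^2\le CXY+C\delta_0X^2$. By (7),
$$X^2\le C\delta_0X^2+CXY+CY^2.$$
For small $\delta_0$ this gives $X\le CY$. ∎

## 4. Convex cones

Let $\mathbb S$ be the unit sphere. For functions on $\mathbb S$, $\nabla$ is the spherical gradient, applied componentwise to $\mathbb R^n$-valued functions, and $\operatorname{div}$ is the surface divergence. Define the forms
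$$\mathcal P(T,Y)=\int_{\mathbb S}\big(\nabla T:\nabla Y-(n-1)T\cdot Y\big),\qquad \mathcal Q(a,b)=\int_{\mathbb S}\big(\nabla a\cdot\nabla b-2n\,ab\big).$$
Write $\mathcal P(T)=\mathcal P(T,T)$ and $\mathcal Q(a)=\mathcal Q(a,a)$.

**Lemma 6.** Let $T$ be a tangent field and $a$ a function with mean zero. Suppose that both are real, belong to $H^1(\mathbb S)$, and vanish on $\{\omega_n<0\}$. Then
$$\mathcal P(T)\ge c\|T\|_{H^1}^2,\qquad \mathcal Q(a)\ge0.$$
If $a$ vanishes on a set of measure at least $(\frac12+\delta)|\mathbb S|$, where $\delta>0$, then $\mathcal Q(a)\ge c_\delta\|a\|^2_{H^1}$.

*Proof.* The first three distinct eigenvalues of $-\Delta_{\mathbb S}$ are $0$, $n-1$ and $2n$.

The field $T(\omega)-T(-\omega)$ has mean zero. So $\mathcal P(T)\ge0$, with equality only if $T$ is linear on the upper hemisphere. A linear field vanishing on the equator has the form $\omega_n e$ with $e$ constant, and it is tangent only if $e=0$.

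The function $a(\omega)+a(-\omega)$ is orthogonal to the harmonics of degrees $0$ and $1$. So $\mathcal Q(a)\ge0$, with equality only if $a$ agrees on the upper hemisphere with a harmonic of degree $2$. A nonzero harmonic cannot vanish on a set of positive measure.

Suppose that one of the coercive bounds fails. Take a sequence, normalized in $H^1$, along which the form tends to $0$. A subsequence converges weakly in $H^1$, strongly in $L^2$, and a.e. The $L^2$ norms are bounded below, so the limit is nonzero. The limit satisfies the same constraints, and the form vanishes on it. This contradicts the equality cases. ∎

Let $K\subset\{x_n>0\}$ be an open convex cone with vertex $0$. Write $x=e^t\omega$, denote $\partial_t$ by a prime, and decompose a vector field as
$$u=e^tU,\qquad U=a\omega+T,\qquad T\cdot\omega=0.$$
Then
$$\operatorname{div}u=a'+na+\operatorname{div}T,\qquad |\nabla u|^2=|U'+U|^2+|\nabla U|^2,\qquad |x|^{-n}dx=dt\,d\omega.$$

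Given $0<\rho\le1/4$, put $t_0=\log\rho$ and
$$g(t)=\min\{1,e^{n(t-t_0)}\},\qquad A(t)=\int_{t_0}^{\max(t,t_0)}a(t_1)\,dt_1 .$$
Our test field is
$$v=e^{(1-n)t}(b\omega+Y),\qquad Y=gT,\qquad b=ga+nA.\tag{10}$$
Since $ng-g'=n\mathbf 1_{t>t_0}$, we have $b'=g(a'+na)$. Hence $\operatorname{div}v=e^{-nt}(b'+\operatorname{div}Y)$ vanishes if $\operatorname{div}u$ does. In $B_\rho$ we have $v=\rho^{-n}u$. If $u$ vanishes outside $K$, so does $v$.

**Lemma 7.** Let $u\in H^1(\mathbb R^n;\mathbb R^n)$ be solenoidal, have compact support in $B_1$, and vanish outside $K$. Put
$$J=\int_{t_0}^0\big(\|U'\|_{\mathbb S}^2+\|U\|^2_{H^1(\mathbb S)}\big)\,dt.$$
Then
$$\int\nabla u:\nabla v\,dx\ge cJ+\frac n2\,\mathcal Q(A(0)).$$

*Proof.* Translating into $K$ and mollifying, we approximate $u$ in $H^1$ by fields in $C^\infty_{c,\sigma}(K\cap B_1)$. For fixed $\rho$ both sides are continuous under this approximation, so we may assume that $u$ is such a field. The flux of $u$ through each sphere vanishes. Thus $a(t)$ and $A(t)$ have mean zero.

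Let $W=b\omega+Y$. Changing variables and integrating by parts in $t$,
$$\begin{aligned}\int\nabla u:\nabla v\,dx&=\iint (U'+U)\cdot(W'-(n-1)W)+\nabla U:\nabla W\\ &=\iint U'\cdot W'-nU'\cdot W-(n-1)U\cdot W+\nabla U:\nabla W.\end{aligned}$$
On the sphere, $\nabla(a\omega):\nabla Y=a\operatorname{div}Y-\nabla a\cdot Y$. Therefore
$$\int_{\mathbb S}\nabla U:\nabla W=\int_{\mathbb S}\nabla T:\nabla Y+\nabla a\cdot\nabla b+(n-1)ab+2a\operatorname{div}Y+2b\operatorname{div}T.$$
The relations $\operatorname{div}T=-(a'+na)$ and $\operatorname{div}Y=-b'$ give
$$\iint(a'b'-na'b)=\iint\operatorname{div}T\operatorname{div}Y,\qquad \iint(2a\operatorname{div}Y+2b\operatorname{div}T)=-2n\iint ab.$$
Consequently
$$\int\nabla u:\nabla v\,dx=\iint\big(T'\cdot Y'-nT'\cdot Y+\operatorname{div}T\operatorname{div}Y\big)+\int\big(\mathcal P(T,Y)+\mathcal Q(a,b)\big)dt.$$

By (10),
$$T'\cdot Y'-nT'\cdot Y=g|T'|^2-n\mathbf 1_{t>t_0}T\cdot T',\qquad \mathcal Q(a,b)=g\mathcal Q(a)+n\mathcal Q(A',A).$$
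We arrive at the identity
$$\int\nabla u:\nabla v\,dx=\int g\Big(\|T'\|^2+\|\operatorname{div}T\|^2+\mathcal P(T)+\mathcal Q(a)\Big)dt+\frac n2\|T(t_0)\|^2+\frac n2\mathcal Q(A(0)).$$
Every term is nonnegative by Lemma 6. Moreover,
$$\int g\|\operatorname{div}T\|^2dt=\int g\|a'+na\|^2dt=\int g\|a'\|^2dt+n^2\int_{t_0}^0\|a\|^2dt.$$
Since $\|\nabla a\|^2=\mathcal Q(a)+2n\|a\|^2$ and $\mathcal P$ is coercive, the lemma follows. ∎

**Proposition 8.** Suppose that $K\cap B_1$ contains a ball of radius $\eta$. Let $u$ be a $(0,0)$-solution in $K\cap B_1$, and let $0<r\le1/4$. Then, at the vertex,
$$E(r)\le C|\log r|^{1/2}E(1).$$
If $|K\cap B_1|\le(\frac12-\delta)|B_1|$ with $\delta>0$, then
$$E(r)\le C_\delta|\log r|^{-1/2}E(1).$$

*Proof.* We may assume that $u$ is real and $E(1)=1$. By (4) we may also assume $\|p\|_{K\cap B_1}\le C$. Since $U$ vanishes on a hemisphere, Poincaré's inequality on $\mathbb S$ gives
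$$\int_{-\infty}^0e^{nt}\big(\|U'\|^2+\|U\|^2_{H^1(\mathbb S)}\big)dt\le C.$$

We first cut $u$ off without changing its divergence. Let
$$\Psi(t)=\int_{-\infty}^te^{n(t_1-t)}T(t_1)\,dt_1.$$
Then $\|\Psi(t)\|_{H^1}\le Ce^{-nt/2}$ and $\Psi'=T-n\Psi$. Also $\operatorname{div}\Psi=-a$, because $(e^{nt}a)'=-e^{nt}\operatorname{div}T$.

Let $\chi(t)$ be smooth, equal to $1$ for $e^t\le1/2$ and to $0$ for $e^t\ge3/4$. Put $\tilde u=e^t(\chi U+\chi'\Psi)$. Its divergence is $\chi'(a+\operatorname{div}\Psi)=0$. So $\tilde u$ satisfies the hypotheses of Lemma 7, equals $u$ on $B_{1/2}$, and has $\|\tilde u\|_{H^1}\le C$.

Form $v$, $A$ and $J$ from $\tilde u$. Take $\zeta\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$. Testing the equation with $\zeta v$ gives
$$\int\nabla\tilde u:\nabla v=\int p\,v\cdot\nabla\zeta+\int\nabla\tilde u:\nabla((1-\zeta)v)\le C\|v\|_{H^1(B_1\setminus B_{1/4})}.$$
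On this annulus $g=1$ and $\|A(t)-A(0)\|_{H^1(\mathbb S)}\le C$. Hence Lemma 7 gives
$$cJ+\tfrac n2\mathcal Q(A(0))\le C\big(1+\|A(0)\|_{H^1(\mathbb S)}\big).\tag{11}$$

In general $\mathcal Q(A(0))\ge0$ and $\|A(0)\|_{H^1}\le C|t_0|^{1/2}J^{1/2}$. So $J\le C|t_0|$, and
$$\int_{B_{1/2}\setminus B_\rho}|\nabla u|^2|x|^{-n}\le C|\log\rho|.$$
Summing over the dyadic annuli in $B_r$ proves the first assertion.

Under the additional hypothesis, $\mathcal Q(A(0))\ge c_\delta\|A(0)\|_{H^1}^2$. Then (11) gives $J\le C_\delta$. Letting $\rho\to0$, we get
$$\int_{B_{1/2}}|\nabla u|^2|x|^{-n}\le C_\delta E(1)^2.$$
By scaling, this implies $E(r)\le C_\delta E(R)$ whenever $r\le R\le1$. By Fubini's theorem, it also implies $\int_0^{1/2}E(R)^2\,dR/R\le C_\delta E(1)^2$. Together these give $E(r)^2\log\frac1{2r}\le C_\delta E(1)^2$. ∎

## 5. Decay at the boundary of a convex domain

For $x\in\partial\Omega$ let
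$$\theta(x,r)=|\Omega\cap B(x,r)|/|B(x,r)|.$$
By convexity, $\theta\le1/2$ and $\theta$ is nonincreasing in $r$.

**Lemma 9.** There are constants $C_0$ and $C_\delta$, for $\delta>0$, with the following property. For every $\delta>0$ and $\tau\in(0,1/8]$ there is $\gamma>0$ such that, if $x\in\partial\Omega$, $r\le1$ and
$$\theta(x,r/2)-\theta(x,r)\le\gamma,\tag{12}$$
then every $(\lambda,f)$-solution in $\Omega\cap B(x,r)$ satisfies:

1. If $\lambda=0$, then $N(\tau r)\le C_0\tau|\log\tau|^{1/2}N(r)+\gamma^{-1}r^2F(r)$.
2. If $\lambda=0$ and $\theta(x,r)\le\frac12-\delta$, then $N(\tau r)\le C_\delta\tau|\log\tau|^{-1/2}N(r)+\gamma^{-1}r^2F(r)$.
3. If $f=0$, $\lambda\in\Sigma$ and $|\lambda|r^2\ge\gamma^{-1}$, then $N(\tau r)\le C_0N(r)$.

*Proof.* Fix $\delta$ and $\tau$. Suppose that one assertion fails for $\gamma=1/k$, for a sequence $k\to\infty$, with domains $\Omega_k$ and solutions $u_k$. Translate, rescale and normalize so that $x=0$, $r=1$ and $N_k(1)=1$.

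The convex sets $U_k=\Omega_k\cap B_1$ contain balls of radius $\eta$. By Blaschke's theorem, a subsequence converges to an open convex set $U$, which contains such a ball and has $0\in\partial U$. The indicator functions converge in $L^1$, and each compact subset of $U$ lies in $U_k$ for large $k$.

By (12), the open convex sets $U\subset(2U)\cap B_1$ have equal measure, so they coincide. Hence $U=K\cap B_1$, where $K=\bigcup_j2^jU$ is a convex cone contained in a half-space.

*Assertions 1 and 2.* Since $N_k(\tau)\le\tau^{-n/2}$, failure forces $F_k(1)\to0$. By (5), a subsequence of $u_k$ converges weakly in $H^1(B_{1/2})$ and strongly in $L^2(B_{1/2})$. The limit is a $(0,0)$-solution in $K\cap B_{1/2}$ with $E(1/2)\le C$.

The limit vanishes on a half-ball, so $N(\tau)\le C\tau E(\tau)$. Proposition 8 now gives $\lim N_k(\tau)\le C\tau|\log\tau|^{1/2}$. In the second case it gives $\lim N_k(\tau)\le C'_\delta\tau|\log\tau|^{-1/2}$. These constants do not depend on $\tau$, so we have a contradiction if $C_0>C$ and $C_\delta>C_\delta'$.

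*Assertion 3.* Now $|\lambda_k|\to\infty$, and (5) gives $\|\nabla u_k\|_{B_{1/2}}\le C|\lambda_k|^{1/2}$. Put $V_k=U_k\cap B_{1/2}$ and $V=K\cap B_{1/2}$. Let $\pi_k=p_k/\lambda_k$, normalized to have mean zero on $V_k$ and extended by zero. Then
$$\nabla\pi_k=-u_k+\lambda_k^{-1}\Delta u_k\quad\text{in }V_k.\tag{13}$$
Let $\phi\in L^2$ be supported in a measurable set $Z\subset V_k$, and test (13) with $\mathcal B(\phi-\phi_{V_k})$. The $L^2$ norm of this field is at most $C\|\phi\|_{L^s}$, and that of its gradient is at most $C\|\phi\|$. Hence
$$\|\pi_k\|_Z\le C|Z|^{1/s-1/2}+C|\lambda_k|^{-1/2}.\tag{14}$$

Pass to weak limits $u_k\rightharpoonup u$ and $\pi_k\rightharpoonup\pi$ in $L^2(B_{1/2})$. On each ball compactly contained in $V$, both $\pi_k$ and, by (13), $\nabla\pi_k$ converge strongly in $H^{-1}$. By (4), $\pi_k\to\pi$ in $L^2_{\rm loc}(V)$. By (14), the convergence is strong in $L^2(B_{1/2})$.

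The limit $u$ is solenoidal, vanishes outside $V$, and equals $-\nabla\pi$ in $V$. So $\pi\in H^1(V)$ is harmonic and satisfies the weak Neumann condition on $\partial K\cap B_{1/2}$. Separation of variables gives
$$\pi=\sum_jc_j|x|^{\mu_j}Y_j(\omega).$$
Here $Y_j$ are the orthonormal Neumann eigenfunctions of $K\cap\mathbb S$, with eigenvalues $\mu_j(\mu_j+n-2)$ and $\mu_j\ge0$.

Every nonzero $\mu_j$ is at least $1$. Indeed, let $h=|x|^{\mu_j}Y_j$ and $d\mathfrak m=e^{-|x|^2/2}dx$. Then $\int_Kh\,d\mathfrak m=0$, and polar coordinates give $\int_K|\nabla h|^2d\mathfrak m=\mu_j\int_Kh^2d\mathfrak m$. The Gaussian Poincaré inequality holds with constant $1$ on every convex set [BL], so $\mu_j\ge1$. It follows that
$$\int_{B_{2\tau}}|u|^2=\sum_j\mu_j|c_j|^2(2\tau)^{2\mu_j+n-2}\le(4\tau)^n\int_{B_{1/2}}|u|^2\le(4\tau)^n.$$

Take $\chi\in C_c^\infty(B_{2\tau})$ with $0\le\chi\le1$ and $\chi=1$ on $B_\tau$. Testing (13) with $\chi\bar u_k$ gives
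$$\int\chi|u_k|^2+\lambda_k^{-1}\int\chi|\nabla u_k|^2=\int\pi_k\bar u_k\cdot\nabla\chi+o(1)\longrightarrow\int\pi\bar u\cdot\nabla\chi=\int\chi|u|^2.$$
The last equality is the Neumann equation tested with $\chi\pi$. By (3), $\limsup N_k(\tau)\le C$ with $C$ independent of $\tau$. This is a contradiction if $C_0>C$. ∎

Below, a *dyadic* number is an integer power of $2$.

**Proposition 10.** Let $x\in\partial\Omega$, $0<r\le R\le1$ and $\varepsilon\in(0,1)$.

(a) A $(0,0)$-solution in $\Omega\cap B(x,R)$ satisfies $N(r)\le C_\varepsilon(r/R)^{1-\varepsilon}N(R)$.

(b) A $(\lambda,0)$-solution there, with $\lambda\in\Sigma$, satisfies $N(r)\le C_\varepsilon(R/r)^{\varepsilon}N(R)$.

(c) Let $u$ solve (1) with $\lambda=0$ and $f\in L^2$. Let $r$ be dyadic, with $\theta(x,r)\le\frac12-\delta$. Then, for some $\beta=\beta(n,\eta,\delta)>0$,
$$\frac{N(r)}r+E(r/2)\le C_\delta\sum_{\substack{r\le R\le1\\ R\text{ dyadic}}}\Big(\frac rR\Big)^\beta R\,F(R).\tag{15}$$

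*Proof.* Consider the radii $r_j=\tau^jR$. By monotonicity of $\theta$, condition (12) fails for at most $1/(2\gamma)$ of them. At those radii we use the trivial bound $N(r_{j+1})\le\tau^{-n/2}N(r_j)$, which costs a bounded factor in total. At the others we use Lemma 9.

For (a), choose $\tau$ with $C_0|\log\tau|^{1/2}\le\tau^{-\varepsilon}$, and iterate assertion 1.

For (b), choose $\tau$ with $C_0\le\tau^{-\varepsilon}$ and $C_0\tau|\log\tau|^{1/2}\le1/2$. If $|\lambda|r_j^2\ge1/\gamma$, use assertion 3. If $|\lambda|r_j^2\le c\gamma$ with $c$ small, regard $u$ as a $(0,-\lambda u)$-solution. Assertion 1 then gives $N(r_{j+1})\le N(r_j)$. The number of remaining indices is bounded independently of $\lambda$, and for them we use the trivial bound.

For (c), choose a dyadic $\tau$ with $C_\delta|\log\tau|^{-1/2}\le1/2$. Define $\beta$ by $\tau^\beta=1/2$, and take $r_j=\tau^j$. For all $r_j\ge r$ we have $\theta(x,r_j)\le\frac12-\delta$. So at those of these radii that satisfy (12), assertion 2 gives
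$$\frac{N(r_{j+1})}{r_{j+1}}\le\frac12\,\frac{N(r_j)}{r_j}+C_\delta r_jF(r_j).$$
Since $\Omega\subset B(x,1)$, the energy estimate gives $N(1)\le CF(1)$. Iterating, we obtain the bound for $N(r)/r$. The bound for $E(r/2)$ then follows from (5). ∎

## 6. Proof of Theorem 1

Assume first that $\Omega$ is smooth and $f$ is real and smooth on $\overline\Omega$. Then $u,p\in C^\infty(\overline\Omega)$ [Ga, Ch. IV]. We prove the estimate with a constant depending only on $n$ and $\eta$.

*Step 1: decomposition into cubes.* Fix dyadic numbers $L\ge8\sqrt n$ and $\ell_0\le\eta/(8L)$. Consider the dyadic cubes $Q$ that meet $\Omega$ and have side $\ell_Q\le\ell_0$. Let $Q^*$ and $B_Q$ be the balls concentric with $Q$ of radii $\sqrt n\,\ell_Q$ and $2\sqrt n\,\ell_Q$.

Call $Q$ *bad* if there are $x_Q,z_Q\in\partial\Omega\cap B_Q$ with $|\nu(x_Q)-\nu(z_Q)|>\delta_0$, and *good* otherwise. All sufficiently small cubes are good, so the maximal good cubes cover $\Omega$. Each of them has side $\ell_0$ or has a bad parent $P$. In the latter case $Q^*\subset B_P$.

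The balls $Q^*$ of the maximal good cubes have bounded overlap. Indeed, suppose that $Q^*$ meets $Q_1^*$ and $\ell_{Q_1}\le\ell_Q/8$. Then the bad parent $P$ of $Q_1$ satisfies $B_P\subset B_Q$, which is impossible. So intersecting balls have comparable radii, and their cubes are disjoint.

For bad $Q$ put $r_Q=L\ell_Q$, so that $B_Q\subset B(x_Q,r_Q/2)$. Apply Proposition 5 in $Q^*$ for each maximal good cube, and sum. The cubes of side $\ell_0$ are handled by the energy estimate. We get
$$\int_\Omega\big(|D^2u|^2+|\nabla p|^2\big)\le C\|f\|^2+C\sum_{Q\text{ bad}}r_Q^{n-2}\Big(\frac{N(x_Q,r_Q)}{r_Q}+E(x_Q,r_Q/2)\Big)^2.\tag{16}$$

*Step 2: a bad cube has a volume deficit.* The wedge
$$\{y\in B(z_Q,r_Q/2):\ (y-z_Q)\cdot\nu(x_Q)<0<(y-z_Q)\cdot\nu(z_Q)\}$$
has opening angle at least $\delta_0$ and misses $\Omega$. Since $(z_Q-x_Q)\cdot\nu(x_Q)\le0$, it lies in the half of $B(x_Q,r_Q)$ that contains $\Omega\cap B(x_Q,r_Q)$. Hence $\theta(x_Q,r_Q)\le\frac12-\delta$ with $\delta=c(n)\delta_0$, and (15) applies at $(x_Q,r_Q)$.

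*Step 3: counting bad cubes.* We claim that for $r\le R\le1$ and $y\in\mathbb R^n$,
$$\#\{Q\text{ bad}:\ r_Q=r,\ |x_Q-y|<2R\}\le C(R/r)^{n-2}.\tag{17}$$
Put $R_1=\min(R,\eta/8)$; we may assume $r\le R_1$. Cover $\partial\Omega\cap B(y,2R)$ by boundedly many balls $B(x,R_1)$ with $x\in\partial\Omega$. It suffices to count the cubes with $x_Q$ in one of them.

Take $x=0$, and let the positive $x_n$-axis pass through the centre of an inscribed ball of radius $\eta$. Let $B'$ denote balls in $\mathbb R^{n-1}$. The lower boundary of $\Omega$ over $B'_\eta$ is the graph of a smooth convex function $\varphi$ with $|\varphi|\le1$. This graph contains $\partial\Omega\cap B_{\eta/2}$, and $|\nabla\varphi|\le4/\eta$ on $B'_{\eta/2}$.

Every convex function $\psi$ on $B'_r$ satisfies $\sup_{B'_{r/2}}|\nabla\psi|\le Cr^{-n}\int_{B'_r}|\psi|$ [EG, §6.3]. Apply this to $\varphi$ minus a suitable affine function, on the ball centred at the projection $x_Q'$ of $x_Q$. Using Poincaré's inequality twice, and $|D^2\varphi|\le\Delta\varphi$, we obtain
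$$\delta_0\le|\nabla\varphi(x_Q')-\nabla\varphi(z_Q')|\le Cr^{2-n}\int_{B'(x_Q',r)}\Delta\varphi.$$
The balls $B'(x_Q',r)$ have bounded overlap, because $\varphi$ is Lipschitz and the cubes are distinct and of equal size. They lie in $B'_{2R_1}$. By the divergence theorem, $\int_{B'_{2R_1}}\Delta\varphi\le CR_1^{n-2}$. This proves (17).

*Step 4: summation.* Let $\Phi=(\mathcal M|f|^s)^{1/s}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. Since $s<2$, we have $\|\Phi\|_{\mathbb R^n}\le C\|f\|$.

By convexity, the ball $W_{Q,R}=B(x_Q+R\nu(x_Q),R/2)$ lies in the shell
$$S_R=\{y:R/2<\operatorname{dist}(y,\Omega)<3R/2\}.$$
On $W_{Q,R}$ we have $F(x_Q,R)\le C\Phi$. By (17), each point lies in at most $C(R/r)^{n-2}$ of the balls $W_{Q,R}$ with $r_Q=r$. Therefore
$$\sum_{Q\text{ bad},\ r_Q=r}r^{n-2}R^2F(x_Q,R)^2\le C\int_{S_R}\Phi^2.$$
By (15) and the Cauchy–Schwarz inequality, the sum in (16) is at most
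$$C\sum_{R\le1}\ \sum_{r\le R}\Big(\frac rR\Big)^\beta\int_{S_R}\Phi^2\le C\sum_{R\le1}\int_{S_R}\Phi^2\le C\|f\|^2.$$
Here $r$ and $R$ are dyadic, so the shells have bounded overlap. This proves the estimate in smooth convex domains. By density it holds there for all $f\in L^2$.

*Step 5: general convex domains.* Exhaust $\Omega$ by increasing smooth convex domains $\Omega_k$, each containing a ball of radius $\eta/2$. Let $u_k$ solve the problem in $\Omega_k$ with force $f$. Then $u_k$ is the projection of $u$, for the Dirichlet inner product, onto the closure of $C^\infty_{c,\sigma}(\Omega_k)$. The union of these increasing spaces is dense in the solenoidal subspace of $H_0^1(\Omega)$. So $u_k\to u$ in $H^1$.

Lower semicontinuity on compact subsets gives $\|D^2u\|_\Omega\le C\|f\|$. Finally, $\nabla p=f+\Delta u$. ∎

As in [K], the estimate passes to nearby fully nonlinear operators.

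**Corollary 11.** Let $\mathcal F$ be a Carathéodory map with $\mathcal F(x,0)=0$ and
$$|\mathcal F(x,X)-\mathcal F(x,Y)-\operatorname{tr}(X-Y)|\le\kappa|X-Y|,\qquad \kappa<1/C_*,$$
where $\operatorname{tr}D^2u=\Delta u$. For each $f\in L^2$, the system $-\mathcal F(\cdot,D^2u)+\nabla p=f$, $\operatorname{div}u=0$ has a unique solution in $(H^2\cap H_0^1)\times(H^1/\mathbb R)$.

*Proof.* Map $w\in H^2\cap H^1_0$ to the Stokes velocity with force $f+\mathcal F(\cdot,D^2w)-\Delta w$. By Theorem 1 this map is a contraction for the norm $\|D^2w\|$. ∎

## 7. Proofs of Theorems 2 and 3

We use the following case of Shen's extrapolation theorem [S1, Theorem 3.3]. The vector-valued form, with constants independent of the target space, is in [T2].

> Let $H$ be a finite-dimensional Hilbert space, let $\mathcal T$ be a bounded linear operator on $L^2(\Omega;H)$, and let $q_1>2$. Suppose that
> $$\Big(r^{-n}\int_{\Omega\cap B(x_0,r)}|\mathcal Tf|^{q_1}\Big)^{1/q_1}\le C_1\Big(r^{-n}\int_{\Omega\cap B(x_0,2r)}|\mathcal Tf|^2\Big)^{1/2}\tag{18}$$
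> whenever $x_0\in\overline\Omega$, $r\le1/2$ and $f=0$ on $B(x_0,2r)$. Then $\mathcal T$ is bounded on $L^q(\Omega;H)$ for $2<q<q_1$. The bound depends only on $n$, $\eta$, $q$, $q_1$, $C_1$ and the $L^2$ norm of $\mathcal T$.

Consider the operators
$$\mathcal T_1:G\mapsto\nabla u,\qquad \mathcal T_2:(f_j)\mapsto(\lambda_ju_j).$$
Both are bounded on $L^2$, by the energy identity and (3). Suppose that the data vanish on $B(x_0,2r)$. Let $y\in\Omega\cap B(x_0,r)$ and $\varrho=\operatorname{dist}(y,\partial\Omega)$. We claim that both operators satisfy
$$|\mathcal Tf(y)|^2\le C_\varepsilon\Big(1+\frac r\varrho\Big)^{2\varepsilon}r^{-n}\int_{\Omega\cap B(x_0,2r)}|\mathcal Tf|^2.\tag{19}$$

If $\varrho\ge r/8$, use (6) in $B(y,r/8)$. For $\mathcal T_1$, apply it to $u$ minus its mean and use Poincaré's inequality.

If $\varrho<r/8$, let $x$ be a boundary point nearest to $y$. Then $B(y,\varrho)\subset B(x,2\varrho)$ and $B(x,r/2)\subset B(x_0,2r)$. For $\mathcal T_1$, combine (6), Proposition 10(a) and Poincaré's inequality:
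$$|\nabla u(y)|\le C\varrho^{-1}N(x,2\varrho)\le C_\varepsilon(r/\varrho)^\varepsilon r^{-1}N(x,r/2)\le C_\varepsilon(r/\varrho)^\varepsilon E(x,r/2).$$
For $\mathcal T_2$, (6) and Proposition 10(b) give
$$|u_j(y)|^2\le C_\varepsilon(r/\varrho)^{2\varepsilon}r^{-n}\int_{B(x,r/2)}|u_j|^2,$$
uniformly in $\lambda_j$. Multiply by $|\lambda_j|^2$ and sum over $j$. This proves (19).

By convexity, $|\{y\in\Omega\cap B(x_0,r):\varrho<t\}|\le Ctr^{n-1}$. So (19) with $\varepsilon=1/(2q_1)$ implies (18), for every $q_1>2$. Thus $\mathcal T_1$ and $\mathcal T_2$ are bounded on $L^q$ for $2\le q<\infty$.

The operator $\mathcal T_1$ is self-adjoint. The adjoint of $\mathcal T_2$ is the same operator with parameters $\bar\lambda_j\in\Sigma$. Duality therefore gives the range $1<q<2$.

For the pressure in Theorem 2, take bounded $\phi$ and use
$$\int p\,\phi=\int(\nabla u+G):\nabla\mathcal B(\phi-\phi_\Omega)$$
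together with the $L^{q'}$ bound for $\nabla\mathcal B$. This completes the proof of Theorem 2 and of the estimate in Theorem 3.

It remains to prove the last sentence of Theorem 3. The space $L^q_\sigma(\Omega)$ is the closure of $C^\infty_{c,\sigma}(\Omega)$ in $L^q$. By dilation and mollification, it consists of the $L^q$ fields whose zero extension is solenoidal. So the maps $\mathcal R(\lambda):f\mapsto u$ extend to a pseudo-resolvent on $L^q_\sigma$, with $\|\lambda\mathcal R(\lambda)\|\le C$.

For $f\in C^\infty_{c,\sigma}$ we have $\lambda\mathcal R(\lambda)f-f=\mathcal R(\lambda)\Delta f\to0$ as $\lambda\to+\infty$. Hence $\mathcal R(\lambda)=(\lambda+A_q)^{-1}$ for a closed, densely defined operator $A_q$, the Stokes operator. Since $\vartheta<\pi$ is arbitrary, $-A_q$ generates a bounded analytic semigroup.

The square-function estimate says that $\{\lambda(\lambda+A_q)^{-1}:\lambda\in\Sigma\}$ is R-bounded. On a closed subspace of $L^q$, R-boundedness in a sector with $\vartheta>\pi/2$ implies maximal $L^r$-regularity for all $1<r<\infty$, by Weis' theorem [W, Theorem 4.2]. ∎
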